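\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Zeros of metaplectic Fourier coefficients]
{Failure of the Riemann Hypothesis for Fourier Coefficients of Higher Metaplectic Eisenstein Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-constant Fourier coefficients of Eisenstein series on the $n$-fold cover of $SL(2)$ are Kubota's Dirichlet series of Gauss sums. For $n=1,2$ they include divisor sums and quadratic $L$-functions. We show that for every $n\ge3$, over the $n$-th cyclotomic field, a positive proportion of their zeros lie off the critical line. The same holds for every nonzero linear combination of them. More precisely, at least $(1-o(1))T/(4\pi\delta)$ zeros with ordinate between $T$ and $2T$ have real part above $\frac12+\delta$, as $\delta\to0$ and $\delta\log T\to\infty$. The results are unconditional. They rest on a general method for transferring zeros from a random model to a Dirichlet series of arbitrary degree, which needs no mean value theorem for the series.
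\end{abstract}
\maketitle

\section{Introduction}

Integrating a metaplectic Eisenstein series against an additive character produces a Dirichlet series whose coefficients are Gauss sums. We work on the $n$-fold cover of $SL(2)$ over $K=\QQ(\mu_n)\subset\CC$, where $\mu_n$ is the group of $n$-th roots of unity. Let $S$ be a finite set of places, containing the infinite places and those dividing $n$, such that the ring $\fo_S$ of $S$-integers is principal. Let $\psi$ be a character of $K_S=\prod_{v\in S}K_v$ that is trivial on $\fo_S$ and on no larger fractional ideal. For nonzero $m,c\in\fo_S$ put $Nc=|\fo_S/c\fo_S|$ and
\[
g(m,c)=\sum_{a\bmod c}\Big(\frac ac\Big)\psi\Big(\frac{am}c\Big),
\]
where $(\frac ac)$ is the $n$-th power residue symbol. Let $\Psi$ be a function on $K_S^\times/K_S^{\times n}$ with $\Psi(uc)(\frac uc)=\Psi(c)$ for $u\in\fo_S^\times$. \emph{Kubota's series} is
\begin{equation}\label{D}
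D(s;\Psi,m)=\sum_{0\ne c\in\fo_S/\fo_S^\times}\frac{\Psi(c)g(m,c)}{(Nc)^{s+1/2}},
\qquad \Re(s)>1 .
\end{equation}
We write $\sF_n$ for the space of all finite sums
\[
F(s)=\sum_j b_j^{-s}D(s;\Psi_j,m_j),\qquad b_j\in\ZZ_{>0}.
\]
Up to elementary factors and $K$-Bessel functions, the non-constant Fourier coefficients of Kubota's Eisenstein series belong to $\sF_n$. The best known example has $n=3$. It is the series $\sum g(1,c)(Nc)^{-s-1/2}$ over $c\equiv1 \pmod 3$ in $\ZZ[e^{2\pi i/3}]$, which underlies the solution of Kummer's problem \cite{HP}.

We use one fact from the theory of Eisenstein series \cite{Ku,KP,Pa,BB}.

\medskip
\noindent\textbf{(K)} \emph{The function $\zeta_K(ns-\frac n2+1)D(s;\Psi,m)$ continues meromorphically to $\CC$. On the part $|\Im(s)|\ge1$ of any vertical strip it is holomorphic and bounded by a power of $|\Im(s)|+1$.}
\medskip

\noindent These functions also satisfy functional equations under $s\mapsto1-s$, with gamma factors of degree $(n-1)[K:\QQ]$. Their critical line is thus $\Re(s)=\frac12$.

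For $n=1$ the function in (K) is essentially a finite divisor sum, with all its zeros on the critical line. For $n=2$ and suitable $\Psi$ it is a quadratic Dirichlet $L$-function, up to finitely many Euler factors. This led Bump \cite[p.~6]{BCKV} to regard the Riemann hypothesis as a property of Fourier coefficients of metaplectic Eisenstein series. Cardon \cite{Ca} verified the property in some cases over function fields. Lagarias and Suzuki \cite{LS} proved the Riemann hypothesis for several other integrals of Eisenstein series, and asked in their \S5 whether the property for Fourier coefficients has a conceptual explanation. The Riemann hypothesis for Dirichlet $L$-functions has recently been proved by Alp\"oge with Claude (see \cite{Ba}); we make no use of this.

Our purpose is to show that the property fails on every higher cover, and that it fails for a positive proportion of the zeros. Let $N_F(\sigma,T)$ count, with multiplicity, the zeros $\rho$ of $F$ with $\Re(\rho)>\sigma$ and $T<\Im(\rho)\le2T$. By (K) and Jensen's formula, the total number of zeros at these heights in any fixed vertical strip is $O(T\log T)$.

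\begin{theorem}\label{th1}
Let $n\ge3$ and let $F\in\sF_n$ be nonzero. There is $c>0$ such that
\[
N_F(\tfrac12,T)\ge c\,T\log T
\]
for all sufficiently large $T$.
\end{theorem}

The theorem covers all linear combinations, so the Riemann hypothesis cannot be restored by diagonalizing the functional equation within $\sF_n$. It follows from a more precise statement about the distance of the zeros from the line.

\begin{theorem}\label{th2}
Let $n\ge3$ and let $F\in\sF_n$ be nonzero. For each $\varepsilon>0$ there is $A$ such that
\begin{equation}\label{main}
N_F(\tfrac12+\delta,T)\ge(1-\varepsilon)\frac{T}{4\pi\delta}
\qquad\text{whenever}\qquad \frac A{\log T}\le\delta\le\frac1A .
\end{equation}
\end{theorem}

Theorem~\ref{th1} is the case $\delta=A/\log T$. By comparison, Selberg's density theorem bounds the corresponding count for $\zeta(s)$ by $O(T^{1-\delta/4}\log T)$ \cite[\S9.19]{Ti}. In \S4 we show that the constant $1/(4\pi)$ is best possible if the mean square of $F$ on the critical line has the size predicted by its diagonal terms.

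The constant comes from a Gaussian analytic function. Let $G(z)$, for $\Re(z)>0$, be the centered complex Gaussian analytic function with
\[
\EE\,G(z)\overline{G(w)}=\frac1{z+\bar w}.
\]
Its zeros are almost surely simple, and their density is $1/(4\pi(\Re z)^2)$ \cite[\S2.4]{HKPV}. Let $X(p)$, for $p$ prime, be independent and uniform on the unit circle, and extend $X$ completely multiplicatively. To a Dirichlet series $F(s)=\sum a(\ell)\ell^{-s}$ with $a(\ell)\ll_\varepsilon\ell^\varepsilon$ we attach the \emph{random model}
\begin{equation}\label{model}
Z_\delta(z)=\delta^{1/2}\sum_{\ell\ge1}a(\ell)X(\ell)\ell^{-1/2-\delta z},\qquad\Re(z)>0.
\end{equation}
The series converges in $L^k$ for every finite $k$.

\begin{theorem}\label{th3}
Let $n\ge3$ and let $F\in\sF_n$ be nonzero. There is a bounded, almost surely positive random variable $V$, independent of $G$, such that as $\delta\to0$ every mixed moment of finitely many values of $Z_\delta$ and $\overline{Z_\delta}$ tends to the corresponding moment of $VG$.
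\end{theorem}

We indicate the ideas of the proofs. For coprime $c,c'$ one has
\begin{equation}\label{tw}
g(m,cc')=\Big(\frac c{c'}\Big)\Big(\frac{c'}c\Big)g(m,c)g(m,c').
\end{equation}
By reciprocity the twisting factor is essentially $(\frac c{c'})^2$. It is trivial for $n\le2$, and one obtains Euler products. For $n\ge3$ it oscillates, and it cancels every term of a moment other than the Gaussian pairings. This gives Theorem~\ref{th3}.

The usual passage from a random model to $F$ requires a mean value theorem for $F$. Here the degree is at least $4$, and no adequate theorem of that kind is known near the critical line. We instead compare $F'/F$ with $P'/P$, where $P$ is a partial sum of $F$. In any degree $F'/F$ is typically $O(\log T)$. If $F$ has few zeros to the right of the line, we can remove the poles of $F'/F$ with a Blaschke product $B$ at small cost. The maximum principle then forces $B$ to be very small at the zeros of $P$, so that $F$ has zeros nearby.

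Earlier work on zeros of series without an Euler product begins with Davenport and Heilbronn \cite{DH}. For linear combinations of $L$-functions it gives $\gg T$ zeros in suitable fixed half-planes or strips \cite{SW,BT,GL}. In the critical strip such counts go back to the method of Borchsenius and Jessen \cite{BJ}, which uses mean values. These zeros have density zero among all zeros. Indeed, Bombieri and Hejhal \cite{BH} showed, under the Riemann hypothesis and a spacing hypothesis, that almost all zeros of a real linear combination of $L$-functions with a common functional equation lie on the line. Theorem~\ref{th1} shows that Kubota's series behave differently. The function $G$ appears as the limit of Dirichlet series with independent coefficients in \cite{BDIM}, and its zeros form the determinantal process of Peres and Vir\'ag \cite{PV}. Soundararajan and Xu \cite{SX} give central limit theorems for weighted sums of $X(\ell)$. The use of \eqref{tw} to obtain bilinear cancellation is due to Heath-Brown and Patterson \cite{HP}.

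In \S2 we prove the general transfer theorem and deduce Theorems~\ref{th1} and~\ref{th2} from Theorem~\ref{th3}. In \S3 we prove Theorem~\ref{th3}. In \S4 we discuss the size of $F$ on the line and the local statistics of its zeros, and \S5 lists open questions. An appendix supplies the algebraic facts on Gauss sums used in \S3.

\section{Proof of Theorems \ref{th1} and \ref{th2}}

The following result assumes no functional equation and places no restriction on the exponent of growth.

\begin{theorem}\label{th4}
Let $F(s)=\sum a(\ell)\ell^{-s}$, with $a(\ell)\ll_\varepsilon\ell^\varepsilon$, have the following properties.

(i) $F=F_1/F_2$, where $F_1,F_2$ are nonzero Dirichlet series, absolutely convergent in some half-plane. For some $\eta>0$ they continue holomorphically, with polynomial growth in $\Im(s)$, to $\Re(s)\ge\frac12-\eta$, $\Im(s)\ge1$. In this region $F_2(s)\ne0$ when $\Re(s)>\frac12$.

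(ii) The random model \eqref{model} satisfies the conclusion of Theorem~\ref{th3}.

Then for each $\varepsilon>0$ there is $A$ such that \eqref{main} holds.
\end{theorem}

We begin with a classical weak type inequality, whose proof follows the usual proof of Kolmogorov's theorem on conjugate functions.

\begin{lemma}\label{weak}
Let $\rho_1,\dots,\rho_M$ be points off the line $\Re(s)=\sigma_0$, and let $v>0$. The set of real $t$ with $|\sum_j(\sigma_0+it-\rho_j)^{-1}|>v$ has measure at most $4\pi M/v$.
\end{lemma}

\begin{proof}
Let $H(s)=\sum(s-\rho_j)^{-1}$, summed over the $M_1$ points to the left of the line. Then $\Re H\ge0$ for $\Re(s)\ge\sigma_0$. The rational function $h=H/(H+v/2)$ is holomorphic there, with $\Re h\ge0$, and $\Re h\ge\frac12$ wherever $|H|\ge v/2$. Since $h(s)=2M_1/(vs)+O(|s|^{-2})$, Cauchy's theorem gives $\int\Re h(\sigma_0+it)\,dt=2\pi M_1/v$. So $|H|\ge v/2$ on a set of measure at most $4\pi M_1/v$. The points on the right are treated by reflection.
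\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Put $\Lambda=\log T$ and $\lambda=\delta\Lambda$. Consider any sequence of pairs $(\delta,T)$ with
\begin{equation}\label{seq}
\delta\to0,\qquad\lambda\to\infty,\qquad N_F(\tfrac12+\delta,T)\le T/\delta .
\end{equation}
It suffices to show that $\liminf\,\delta N_F(\frac12+\delta,T)/T\ge1/(4\pi)$. We may assume that this ratio converges. After increasing $\delta$ by an arbitrarily small amount, we may also assume that $F$ has no zero on the line $\Re(s)=\sigma_0:=\frac12+\delta$. Implied constants may depend on $F$ and on the compact sets under discussion.

Let $t$ be uniformly distributed on $[T+2,2T-2]$, and put
\[
P(s)=\sum_{\ell\le T}a(\ell)\ell^{-s},\qquad p_t(z)=\delta^{1/2}P(\tfrac12+it+\delta z).
\]

\smallskip
\emph{Step 1: $p_t$ converges in law to $VG$, locally uniformly in $\Re(z)>0$.}
The second moment in (ii) gives $\sum|a(\ell)|^2\ell^{-1-x}\ll1/x$ for small $x>0$. It follows that
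\begin{equation}\label{ms}
\sum_\ell|a(\ell)|^2(\log\ell)^{j}\ell^{-1-x}\ll x^{-1-j}\qquad(j=0,2).
\end{equation}
By the mean value theorem for Dirichlet polynomials, $\EE|p_t(z)|^2$ is locally bounded. Hence the laws of the $p_t$ are tight.

Let $Y=T^{1/\sqrt\lambda}$. Define $p_t^*$ and $Z_\delta^*$ by inserting the weight $\max(0,1-\log\ell/\log Y)$ in $p_t$ and $Z_\delta$. By \eqref{ms},
\[
\EE|p_t(z)-p_t^*(z)|^2+\EE|Z_\delta(z)-Z_\delta^*(z)|^2\ll(\delta\log Y)^{-2}=1/\lambda .
\]
The function $Z^*_\delta$ is an average of vertical translates of $Z_\delta$ against a Fej\'er kernel, and these translates all have the same law. So $Z_\delta^*(z)$ is bounded in every $L^k$. By H\"older's inequality its mixed moments have the same limits as those of $Z_\delta$. Finally, each mixed moment of $p_t^*$ differs from that of $Z_\delta^*$ by $O(Y^{O(1)}/T)=o(1)$, as one sees by integrating term by term. The finite-dimensional laws of $VG$ are determined by their moments, since $V$ is bounded. This proves the claim.

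\smallskip
\emph{Step 2: the logarithmic derivative.}
Fix $\sigma_1\ge3$ so large that for $\Re(s)\ge\sigma_1$ the first nonzero term of each of $F,F_1,F_2$ is at least twice the sum of the absolute values of the other terms. Apply Jensen's formula and the Borel--Carath\'eodory lemma \cite[\S6.1]{MV} to $F_1$ and $F_2$ in discs of radius $\sigma_1-\frac12+\eta$ centered on $\Re(s)=\sigma_1$. We find that $[T,2T]$ is covered by $O(T)$ intervals $I$ of fixed length such that
\begin{equation}\label{pf}
\frac{F_j'}{F_j}(s)=\sum_{\rho\in R_{j,I}}\frac1{s-\rho}+O(\Lambda)
\qquad(\tfrac12\le\Re(s)\le\sigma_1,\ \Im(s)\in I),
\end{equation}
where $R_{j,I}$ is a multiset of $O(\Lambda)$ zeros of $F_j$. Lemma~\ref{weak} now gives
\begin{equation}\label{ld}
\int_T^{2T}\log^+\Big|\frac1\Lambda\frac{F'}F(\sigma_0+i\tau)\Big|\,d\tau\ll T .
\end{equation}
By \eqref{pf} we can also choose $T_1\in(T,T+1)$ and $T_2\in(2T-1,2T)$ such that $F'/F\ll\Lambda^2$ on the half-lines $\Im(s)=T_1,T_2$, $\Re(s)\ge\frac12$.

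\smallskip
\emph{Step 3: the maximum principle.}
Let $\rho$ run over the zeros counted by $N_F(\sigma_0,T)$, and put
\[
B(s)=\prod_\rho\frac{s-\rho}{s+\bar\rho-2\sigma_0},\qquad W=P'-P\,\frac{F'}F .
\]
Then $|B|\le1$ for $\Re(s)\ge\sigma_0$. Moreover $BF'/F$ is holomorphic on the closed half-strip $\Omega$ given by $\Re(s)\ge\sigma_0$, $T_1\le\Im(s)\le T_2$. In particular
\begin{equation}\label{key}
(BW)(s)=B(s)P'(s)\qquad\text{at every zero $s\in\Omega$ of $P$.}
\end{equation}
With $Q=F-P$ we have $W=(P'Q-PQ')/F$. So $W(s)\ll T^{2-\Re(s)}$ for $\Re(s)\ge\sigma_1$. Consider the subharmonic function
\[
u(s)=\log\frac{\delta^{1/2}|(BW)(s)|}{\Lambda}+(\Re(s)-\sigma_0)\Lambda
\]
on $\Omega$. It is bounded above, and on the horizontal sides it is at most $C\Lambda$ for a constant $C$. On the vertical side,
\[
u^+\le\log2+\log^+\frac{\delta^{1/2}|P'|}\Lambda+\log^+(\delta^{1/2}|P|)+\log^+\Big|\frac{F'}{\Lambda F}\Big| .
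\]
By \eqref{ms}, \eqref{ld} and $\Lambda\ge1/\delta$, the integral of $u^+$ along this side is $O(T)$. The Phragm\'en--Lindel\"of principle gives, for $x>0$ and $T_1<\tau<T_2$,
\begin{align*}
u^+(\sigma_0+x+i\tau)\le{}&\frac1\pi\int_{T_1}^{T_2}\frac{x\,u^+(\sigma_0+i\tau')}{x^2+(\tau-\tau')^2}\,d\tau'\\
&+C\Lambda\Big(\arctan\frac x{\tau-T_1}+\arctan\frac x{T_2-\tau}\Big).
\end{align*}
Integrating in $\tau$, we obtain
\begin{equation}\label{uplus}
\int_{T_1}^{T_2}u^+(\sigma_0+x+i\tau)\,d\tau\ll T\qquad(0<x\le1).
\end{equation}

Let $\mathcal C$ be a compact subset of $\Re(z)>1$. By \eqref{uplus} and the sub-mean value inequality, $\sup_{z\in\mathcal C}u^+(\frac12+it+\delta z)$ has bounded expectation. At $s=\frac12+it+\delta z$ we have
\[
\delta^{3/2}|(BW)(s)|=\lambda e^{-\lambda(\Re(z)-1)}e^{u(s)} .
\]
This therefore tends to $0$ in probability, uniformly on $\mathcal C$. Put $b_t(z)=B(\frac12+it+\delta z)$. By \eqref{key},
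\begin{equation}\label{small}
\max\{|b_t(z)p_t'(z)|:\ z\in\mathcal C,\ p_t(z)=0\}\longrightarrow0
\quad\text{in probability},
\end{equation}
where an empty maximum is $0$.

\smallskip
\emph{Step 4: passage to the limit.}
The functions $b_t$ are bounded by $1$ on $\Re(z)>1$. Along a subsequence, $(p_t,b_t)$ thus converges in law to a pair $(p,b)$, in which $p$ has the law of $VG$. By \eqref{seq},
\[
-\int_{-\infty}^\infty\log|B(\sigma_0+\delta+i\tau)|\,d\tau
=2\pi\sum_\rho\min(\delta,\Re(\rho)-\sigma_0)\le2\pi T .
\]
So $-\log|b_t(2)|$ has bounded expectation, and almost surely $b$ is not identically zero.

By Skorokhod's theorem, and after taking a further subsequence, we may suppose that the convergence of $(p_t,b_t)$ and the limit \eqref{small} hold almost surely for all $\mathcal C$. Let $z_0$ be a zero of $p$ with $\Re(z_0)>1$. By Hurwitz's theorem it is a limit of zeros of $p_t$. Hence \eqref{small} gives $b(z_0)p'(z_0)=0$. The zeros of $p$ are simple, so \emph{every zero of $p$ in $\Re(z)>1$ is a zero of $b$.}

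Let $U=\{\Re(z)>1,\ 0<\Im(z)<1\}$, and write $\nu(f)$ for the number of zeros of $f$ in $U$. Each $\rho$ contributes to $\nu(b_t)$ only for $t$ in an interval of length $\delta$. Hurwitz's theorem and Fatou's lemma give
\begin{equation}\label{fatou}
\lim\frac{\delta N_F(\sigma_0,T)}T\ge\liminf\EE\,\nu(b_t)\ge\EE\,\nu(b)\ge\EE\,\nu(p)=\frac1{4\pi}.
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Let $F\in\sF_n$ be nonzero. Its coefficients are $O(\ell^\varepsilon)$ because $g(m,c)\ll_m(Nc)^{1/2}$. By (K), condition (i) holds with $F_2(s)=\zeta_K(ns-\frac n2+1)$ and $F_1=F_2F$. Condition (ii) is Theorem~\ref{th3}. This gives Theorem~\ref{th2}, and hence Theorem~\ref{th1}.
\end{proof}

\section{Proof of Theorem \ref{th3}}

Fix $n\ge3$ and a nonzero $F\in\sF_n$. For $\alpha\in\mathrm{Gal}(K/\QQ)$ choose an integer $t(\alpha)$ such that $\alpha$ acts on $\mu_n$ by the $t(\alpha)$-th power. Put
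\[
\Gamma=\{\alpha:\ 2t(\alpha)\equiv2 \bmod n\}.
\]
This group has order $2$ if $4\mid n$ and is trivial otherwise.

We first rewrite $F$ as a sum over ideals. Given a positive integer $f$, call an integral ideal of $K$ \emph{good} if it is prime to $f$. Let $\sH$ be the ray class group modulo $f$. A \emph{class function} of one or more good ideals is one that depends only on their classes in $\sH$. We write $\doteq$ for equality up to a factor that is a $\mu_n$-valued class function. The next lemma is proved in the appendix.

\begin{lemma}\label{alg}
One can choose $f$, divisible by the finite places in $S$, and a generator $c_\fa$ of $\fa\fo_S$ for each good $\fa$, so that
\[
\gamma(\fa)=\frac{g(1,c_\fa)}{(N\fa)^{1/2}}\qquad\text{and}\qquad\{\fa,\fb\}=\Big(\frac{c_\fa}{\fb}\Big)^2
\]
have the following properties.

(a) $|\gamma(\fa)|=1$ if $\fa$ is squarefree, and $\gamma(\fa)=0$ otherwise.

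(b) For coprime $\fa,\fb$ and $\alpha\in\Gamma$,
\[
\gamma(\fa\fb)\doteq\gamma(\fa)\gamma(\fb)\{\fa,\fb\},\qquad
\{\fa,\fb\}\doteq\{\fb,\fa\}\doteq\{\alpha\fa,\alpha\fb\}.
\]

(c) For $x\in K^\times$, the map $\fb\mapsto(\frac x\fb)$ is a ray class character modulo $f$ times the product of the good primes $\fq$ with $v_\fq(x)\ne0$. It is ramified at a good prime $\fq$ if and only if $n\nmid v_\fq(x)$.

(d) There are class functions $h_b$, indexed by finitely many positive integers $b$ composed of primes dividing $f$, such that
\[
F(s)=\sum_b b^{-s}\sum_{\fa\ \mathrm{good}}h_b(\fa)\gamma(\fa)(N\fa)^{-s}.
\]
\end{lemma}

From now on all ideals are good. The letters $\fp,\fq$ denote primes of degree one, with norms $p,q$; thus $p$ and $q$ split completely in $K$. We use Landau's bound \cite{La} in the weak form
\begin{equation}\label{PV}
\sum_{N\fa\le x}\chi(\fa)\ll(N\fm)^{C}x^{1-1/r},\qquad r=[K:\QQ],
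\end{equation}
for non-principal ray class characters $\chi$ modulo $\fm$. By partial summation it gives
\begin{equation}\label{L1}
L(1+\delta,\chi)\ll\log(2N\fm).
\end{equation}

The next lemma is a bilinear estimate of a standard kind. The use of H\"older's inequality follows \cite{FIMR}.

\begin{lemma}\label{bil}
Let $\alpha,\alpha'\in\mathrm{Gal}(K/\QQ)$, and let $e,e'\in\{0,1\}$ be not both $0$. Exclude the case in which $e=e'=1$ and $\alpha=\alpha'\in\Gamma$. Put
\[
\phi(\fp,\fq)=\{\fq,\fp\}^{e}\{\alpha'\fq,\alpha\fp\}^{-e'}\quad(p\ne q),\qquad\phi(\fp,\fq)=0\quad(p=q).
\]
There is $\eta>0$ such that, whenever $|x_\fp|,|x'_\fq|\le1$,
\[
\Sigma:=\sum_{P<p\le2P}\ \sum_{Q<q\le2Q}x_\fp x'_\fq\,\phi(\fp,\fq)\ll PQ\min(P,Q)^{-\eta}.
\]
\end{lemma}

\begin{proof}
After fixing the classes of $\fp$ and $\fq$, Lemma~\ref{alg}(b) lets us exchange their roles. So assume $Q\le P$. By Galois equivariance of the residue symbol, $\phi(\fp,\fq)=\phi_\fq(\fp)$, where
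\[
\phi_\fq(\fa)=\Big(\frac{w_\fq}\fa\Big),\qquad w_\fq=c_\fq^{2e}\,(\alpha^{-1}c_{\alpha'\fq})^{-2e't(\alpha)} .
\]
We regard $\phi_\fq$ as a character modulo $qf$. If $e=e'=1$ and $\alpha=\alpha'$, then $v_\fq(w_\fq)=2-2t(\alpha)$. In the other cases $w_\fq$ has valuation $2$ or $-2t(\alpha)$ at some prime above $q$. Since $n\ge3$, the hypothesis ensures that this valuation is not divisible by $n$. Hence $\phi_\fq\overline{\phi_{\fq'}}$ is non-principal for $q\ne q'$.

Let $j$ be a large fixed integer and $x=(2P)^j$. By H\"older's inequality,
\[
|\Sigma|^j\ll Q^{j-1}\Big|\sum_{N\fa\le x}A_\fa\sum_\fq\epsilon_\fq\phi_\fq(\fa)\Big|
\]
for some $|A_\fa|\le j!$ and $|\epsilon_\fq|=1$. By Cauchy's inequality and \eqref{PV}, the square of the double sum is $\ll x(Qx+Q^{C'}x^{1-1/r})$, with $C'$ independent of $j$. This is $\ll Qx^2$ once $j\ge C'r$. So we may take $\eta=1/(2j)$.
\end{proof}

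For a class function $h$ put
\[
Z_\delta(h,z)=\delta^{1/2}\sum_\fa h(\fa)\gamma(\fa)X(N\fa)(N\fa)^{-1/2-\delta z}.
\]
Let $\langle h,h'\rangle$ be the mean of $h\overline{h'}$ over $\sH$. Expanding in characters of $\sH$, we find $\kappa>0$ such that for $\Re(z)>0$
\begin{equation}\label{diag}
\lim_{\delta\to0}\ \delta\sum_{\fa\ \mathrm{squarefree}}h(\fa)\overline{h'(\fa)}(N\fa)^{-1-\delta z}=\frac{\kappa\langle h,h'\rangle}z .
\end{equation}

\begin{lemma}\label{wick}
For fixed class functions $h_i,h'_j$ and points $z_i,w_j$ of positive real part, the moment
\[
\EE\prod_{i=1}^kZ_\delta(h_i,z_i)\prod_{j=1}^{k'}\overline{Z_\delta(h'_j,w_j)}
\]
tends to $0$ as $\delta\to0$ if $k\ne k'$. If $k=k'$ it tends to
\[
\sum_{\pi\in S_k}\prod_{i=1}^k\frac{\kappa\langle h_i,h'_{\pi(i)}\rangle}{z_i+\overline{w_{\pi(i)}}}.
\]
\end{lemma}

\begin{proof}
A \emph{configuration} is a tuple $(\fa_1,\dots,\fa_k;\fb_1,\dots,\fb_{k'})$ of squarefree ideals with $\prod N\fa_i=\prod N\fb_j$. Call this common value its \emph{norm} $\mathcal N$. The moment is $\delta^{(k+k')/2}$ times the sum, over all configurations, of
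\begin{equation}\label{term}
\prod_i\frac{h_i(\fa_i)\gamma(\fa_i)}{(N\fa_i)^{1/2+\delta z_i}}\prod_j\frac{\overline{h'_j(\fb_j)\gamma(\fb_j)}}{(N\fb_j)^{1/2+\delta\bar w_j}} .
\end{equation}
We call a part of this sum \emph{negligible} if it is $o(\delta^{-(k+k')/2})$. Each term is $O(\mathcal N^{-1-c\delta})$ for a fixed $c>0$. There are at most $d(\mathcal N)^{O(1)}$ configurations of norm $\mathcal N$, where $d$ is the divisor function. So the sum of the absolute values is $O(\delta^{-B})$ for some $B$. Put $y=\delta^{-(B+2)/\eta}$, with $\eta$ as in Lemma~\ref{bil}.

Call a rational prime $p$ \emph{simple} for a configuration if $p>y$ and $p$ divides $\mathcal N$ exactly once. In that case one prime $\fp$ of norm $p$ divides one $\fa_i$, and one conjugate $\alpha\fp$ divides one $\fb_j$. We call $(i,j,\alpha)$ the \emph{type} of $p$. Deleting all simple primes leaves a configuration that we call the \emph{core}. Its norm $R$ is a $y$-smooth number times a squarefull number. Using $\log 2R\ll R^{1/(C\log y)}\log y$ and an Euler product, we get for each fixed $C\ge1$
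\begin{equation}\label{core}
\sum_{\text{cores}}\frac{(d(R)\log2R)^C}R\ll(\log y)^{O(1)} .
\end{equation}

Given types $(i,j,\alpha)$ and $(i',j',\alpha')$, let $e=1$ if $i=i'$ and $e=0$ otherwise. Define $e'$ likewise from $j,j'$. We say that the types \emph{interact} if $e,e',\alpha,\alpha'$ satisfy the hypothesis of Lemma~\ref{bil}. Thus distinct types interact exactly when $i=i'$ or $j=j'$, and a type interacts with itself exactly when $\alpha\notin\Gamma$. We sort the configurations into finitely many families, according to whether each type occurs never, once, or at least twice.

\smallskip
\emph{Step 1: families with two simple primes whose types interact are negligible.}
Fix such a pair of types for the family. Let $p$ be the largest simple prime of the first type and $q$ the largest of the second. If the types coincide, take the two largest in either order and insert a factor $\frac12$. Fix the rest of the configuration. Apart from $p\ne q$, the conditions on $\fp$ and $\fq$ are then independent. Each norm must exceed $y$ and the remaining simple primes of its type, and must not divide the remaining norm.

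By Lemma~\ref{alg}(b),
\[
\gamma(\fa\fq\fp)\doteq\gamma(\fa)\cdot\gamma(\fp)\{\fa,\fp\}\cdot\gamma(\fq)\{\fa,\fq\}\cdot\{\fq,\fp\}.
\]
Once the classes of $\fp$ and $\fq$ are fixed, \eqref{term} is therefore $\phi(\fp,\fq)$ times a function of $\fp$ times a function of $\fq$. Apply Lemma~\ref{bil} in dyadic ranges $P,Q\ge y$. Since $\sum_{P,Q}(PQ)^{-c\delta}\ll\delta^{-2}$, the whole family contributes $O(\delta^{-B}\delta^{-2}y^{-\eta})=O(1)$.

\smallskip
\emph{Step 2: reduction to matchings.}
In each remaining family the types that occur have distinct $i$ and distinct $j$. A type with $\alpha\notin\Gamma$ occurs at most once. In the sum of absolute values, a type that occurs once contributes a factor $O(\log(1/\delta))$, and any type contributes at most $\zeta_K(1+c\delta)\ll1/\delta$. By \eqref{core}, the sum of absolute values is negligible unless $k=k'$ and there occur $k$ types with $\alpha\in\Gamma$. This settles the case $k\ne k'$.

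Let $k=k'$. Up to a negligible error, the sum is now the total, over $\pi\in S_k$ and $\alpha_1,\dots,\alpha_k\in\Gamma$, of the sums over those configurations whose simple primes all have types among $(i,\pi(i),\alpha_i)$, $1\le i\le k$. We need not require that each of these types occurs, since the configurations that omit one are negligible in absolute value.

\smallskip
\emph{Step 3: reduction to the diagonal.}
Fix $\pi$, the $\alpha_i$, and a core $(\fr_i;\fs_j)$ of norm $R$. Write $\fa_i=\fr_i\fe_i$ and $\fb_{\pi(i)}=\fs_{\pi(i)}\,\alpha_i\fe_i$, and put $u_i=z_i+\overline{w_{\pi(i)}}$. By Lemma~\ref{alg}(b), the term \eqref{term} is a factor $O(1/R)$ depending on the core, times $\prod_i\Phi_i(\fe_i)(N\fe_i)^{-1-\delta u_i}$. Here
\[
\Phi_i(\fe)=H_i(\fe)\,\vartheta_i(\fe)\,\{\fr_i,\fe\}\{\fs_{\pi(i)},\alpha_i\fe\}^{-1},\qquad
\vartheta_i(\fe)=\gamma(\fe)\overline{\gamma(\alpha_i\fe)},
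\]
and $H_i$ is a uniformly bounded class function.

We expand each $\Phi_i$ as a sum of $O(1)$ multiplicative functions $f_i$ of modulus $1$, with bounded coefficients. If $\alpha_i=1$, then $\vartheta_i=1$, and we expand $H_i$ in characters of $\sH$. Each $f_i$ is then a ray class character whose modulus has norm $O(R^2)$. If $\fr_i\ne\fs_{\pi(i)}$, it is non-principal by Lemma~\ref{alg}(c), because these ideals are squarefree and $n\nmid2$.

Suppose that $\alpha_i\ne1$, which happens only if $4\mid n$. Lemma~\ref{alg}(b) gives $\vartheta_i(\fe\fe')\doteq\vartheta_i(\fe)\vartheta_i(\fe')$. Build up $\fe$ one prime at a time, taking the ray classes in a fixed order. We see that $H_i(\fe)\vartheta_i(\fe)/\prod_{\fp\mid\fe}\vartheta_i(\fp)$ depends only on the number of prime factors of $\fe$ in each class, and only on these numbers modulo $M=n|\sH|$. Finite Fourier expansion gives the required functions $f_i$, and they satisfy $f_i(\fp)^M=\vartheta_i(\fp)^M$.

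In this case $\vartheta_i(\fp)^n$ is the quotient of the $n$-th powers of the Gauss sums at $\fp$ and $\alpha_i\fp$. By Weil's theorem \cite{We} it is the value at $\fp$ of a unitary Hecke character. By Stickelberger's theorem, the valuations of $g(1,c_\fp)^n$ at the primes above $p$ are the distinct integers between $0$ and $n$ prime to $n$. Replacing $\fp$ by $\alpha_i\fp$ permutes them non-trivially, so $\vartheta_i(\fp)$ is not a root of unity. Hence $f_i(\fp)^M=\xi(\fp)$ for a fixed non-trivial Hecke character $\xi$.

For each choice of the $f_i$, the sum over $\fe_1,\dots,\fe_k$ is the Euler product
\[
\prod_{p>y,\ p\nmid R}\Big(1+\sum_i\sum_{N\fp=p}\frac{f_i(\fp)}{p^{1+\delta u_i}}\Big)\ll\prod_iE_i,
\qquad E_i=\exp\Re\!\!\sum_{\substack{y<N\fp\le e^{1/\delta}\\ N\fp\nmid R}}\!\frac{f_i(\fp)}{N\fp}.
\]
Always $E_i\ll1/\delta$. The omitted primes account for a factor of at most $\mathcal E=(d(R)\log y)^{O(1)}$. If $f_i$ is a non-principal ray class character, \eqref{L1} gives $E_i\ll\mathcal E\log2R$. If $\alpha_i\ne1$, we use
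\[
1-\Re f_i(\fp)\ge M^{-2}(1-\Re\xi(\fp))
\]
and the boundedness of $L(1+\delta,\xi)$ to get $E_i\ll\mathcal E\delta^{-1+1/M^2}$. In either case we save a power of $\delta$. By \eqref{core}, everything is negligible except the terms with $\alpha_i=1$ and $\fr_i=\fs_{\pi(i)}$ for all $i$.

These terms come precisely from the configurations with $\fa_i=\fb_{\pi(i)}$ for all $i$. Their sum factors, and \eqref{diag} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
By Lemma~\ref{alg}(d),
\[
Z_\delta(z)=\sum_bX(b)b^{-1/2-\delta z}Z_\delta(h_b,z).
\]
The variables $X(b)$ are independent of the $Z_\delta(h_b,\cdot)$. The limits in Lemma~\ref{wick} are the moments of a complex Gaussian family. So, conditionally on the $X(b)$, the moments of $Z_\delta$ tend uniformly to those of $VG$, where
\[
V^2=\kappa\langle h,h\rangle,\qquad h=\sum_bX(b)b^{-1/2}h_b .
\]
Clearly $V$ is bounded. Since $F\ne0$, some $h_b$ is nonzero on some class. The value of $h$ on that class is a nonzero polynomial in the $X(p)$ with $p\mid f$. Hence $V>0$ almost surely.
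\end{proof}

\section{Distribution of Zeros}

Theorem~\ref{th2} gives a lower bound for $F$ on the critical line, and its proof identifies the local statistics of the zeros whenever \eqref{main} is sharp.

\begin{theorem}\label{th5}
Let $n\ge3$ and let $F\in\sF_n$ be nonzero.

(1) As $T\to\infty$,
\[
\frac1T\int_T^{2T}\log|F(\tfrac12+it)|\,dt\ge(\tfrac12-o(1))\log\log T .
\]

(2) If $\int_T^{2T}|F(\frac12+it)|^2dt\le T(\log T)^{1+o(1)}$, then the constant $1/(4\pi)$ in Theorem~\ref{th2} cannot be increased.

(3) Suppose that $N_F(\frac12+\delta,T)\sim T/(4\pi\delta)$ along a sequence with $\delta\to0$ and $\delta\log T\to\infty$. For $t$ uniform in $[T,2T]$, the zeros of $z\mapsto F(\frac12+it+\delta z)$ in $\Re(z)>1$ then converge in law to the zeros of $G$ in that half-plane.
\end{theorem}

\begin{proof}
Littlewood's lemma \cite[\S9.9]{Ti}, with \eqref{pf} to bound the variation of $\arg F$, gives
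\[
\int_T^{2T}\log|F(\tfrac12+it)|\,dt=2\pi\int_0^\infty N_F(\tfrac12+\delta,T)\,d\delta+O(T).
\]
Inserting \eqref{main} proves (1). A larger constant in \eqref{main} would give a constant above $\frac12$ in (1). By concavity of the logarithm this contradicts the hypothesis of (2).

Under the hypothesis of (3), equality holds throughout \eqref{fatou}, both for $U$ and for its vertical translates. So in every subsequential limit $b$ and $p$ have the same zeros in $\Re(z)>1$, with multiplicity. Hurwitz's theorem finishes the proof.
\end{proof}

\section{Concluding Remarks}

We have not found the conceptual explanation that Lagarias and Suzuki asked for. Our results limit the form it could take. The Eisenstein series on all the covers have meromorphic continuations and functional equations, and they satisfy Maass--Selberg relations. No argument that uses only properties common to all the covers can place even almost all zeros of the Fourier coefficients on the line. In our proof the dividing line is the triviality of $(\frac c{c'})^2$, which is also the condition under which \eqref{tw} yields Euler products.

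Theorem~\ref{th2} is only a lower bound. We expect that $N_F(\frac12+\delta,T)\sim T/(4\pi\delta)$ as $\delta\to0$ and $\delta\log T\to\infty$, but we have no matching upper bound. We also obtain no information about the zeros on the line, and no numerical value for $c$ in Theorem~\ref{th1}.

We have worked over the smallest field on which the cover exists. Over a larger field, automorphisms that fix $\mu_n$ produce further main terms in Lemma~\ref{wick}, and these would have to be evaluated. Theorem~\ref{th4} applies without change.

\section{Appendix: Gauss sums as functions of ideals}

We prove Lemma~\ref{alg}. Besides \eqref{tw}, we use the following elementary facts (see \cite{BB}). For a unit $u$ one has $g(m,uc)=(\frac uc)g(m,c)$. For $c$ prime to $m$ one has $g(m,c)=(\frac mc)^{-1}g(1,c)$. For a prime $\varpi$ one has $|g(1,\varpi)|^2=N\varpi$, and $g(m,\varpi^k)=0$ when $k>v_\varpi(m)+1$. Part (a) follows at once.

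Call a rational prime \emph{bad} if it lies below a place of $S$, or divides one of the numbers $b_j$, $Nm_j$ in the definition of $F$. Let $S'$ consist of the infinite places and all places above bad primes. The \emph{local class} of $x\in K^\times$ is its image in $\prod_{v\in S'}K_v^\times/K_v^{\times n}$. Let $f$ be a power of the product of the bad primes, so high that every $x\equiv1\bmod f$ has trivial local class. This is possible because $K$ is totally complex.

In each ray class choose a good ideal $\fa_0$ and a generator $c_{\fa_0}$ of $\fa_0\fo_S$. For any other good $\fa$ in that class, write $\fa=x\fa_0$ with $x\equiv1\bmod f$, and set $c_\fa=xc_{\fa_0}$. The local class of $c_\fa$ is then a class function of $\fa$. Hilbert's reciprocity law has two consequences. First, $(\frac{c_\fa}\fb)\doteq(\frac{c_\fb}\fa)$ for coprime $\fa,\fb$. Second, for an $S'$-unit $u$ the symbol $(\frac u\fb)$ depends only on the local class of $u$ and the ray class of $\fb$.

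The quotient $c_{\fa\fb}/(c_\fa c_\fb)$ is an $S$-unit whose local class is a class function of $\fa,\fb$. Together with \eqref{tw}, this gives the formula for $\gamma(\fa\fb)$ in (b). For $\alpha\in\Gamma$, Galois equivariance gives $\{\alpha\fa,\alpha\fb\}=(\frac{\alpha^{-1}c_{\alpha\fa}}\fb)^2$. Here $\alpha^{-1}(c_{\alpha\fa})/c_\fa$ is an $S'$-unit whose local class is a class function of $\fa$. This completes (b). Part (c) is Artin reciprocity for the Kummer extension $K(x^{1/n})/K$, which is at most tamely ramified at good primes.

For (d), write the variable in \eqref{D} as $c=uc_\fa$. Here $\fa$ is good, and $u$ runs over generators of the ideals of $\fo_S$ supported on $S'$. Then
\[
\Psi(c)g(m,c)=\Psi(uc_\fa)\Big(\frac{u/m}{\fa}\Big)\Big(\frac{c_\fa}u\Big)g(m,u)\,g(1,c_\fa).
\]
Only finitely many $u$ have $g(m,u)\ne0$. For each of them the first three factors on the right are class functions of $\fa$. Collecting the terms with the same value of $b=b_jNu$ gives (d). \qed

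\end{document}
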